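\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}

\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\II{\mathbb{I}}
\newcommand\cM{\mathcal{M}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\bA{\mathbf{A}}
\newcommand\bB{\mathbf{B}}
\newcommand\bP{\mathbf{P}}
\newcommand\bX{\mathbf{X}}
\newcommand\bY{\mathbf{Y}}
\newcommand\bZ{\mathbf{Z}}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\renewcommand\ge{\geqslant}
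\renewcommand\le{\leqslant}

\title{A product theorem for finite simple groups of Lie type,\\ uniform in the rank and in the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exponent in the product theorem of Breuillard--Green--Tao and Pyber--Szab\'o necessarily decays with the rank. We show that for sets of polynomial size, concentration on a subgroup is the only reason for this. For every $\eta>0$ there is $\eps>0$, such that every subset $A$ of a finite simple group of Lie type $G$ with $|A|\le |G|^{1-\eta}$ either satisfies $|A^3|\ge |G|^{\eps}|A|$, or has more than a $[G:H]^{-\eta}$ fraction of its elements in one coset of a subgroup $H$ of index at least $|G|^{\eps}$. The constant $\eps$ does not depend on the rank, the field, or the characteristic.

We deduce that a symmetric set which is not concentrated on any coset has bounded covering number. For such sets, this removes the conjugations from the Liebeck--Nikolov--Shalev decomposition. The proof rests on a polynomial Freiman--Ruzsa theorem for sums of dilates whose exponent is independent of the characteristic.
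\end{abstract}

\section{Introduction}

A guiding principle in the theory of growth is that a subset $A$ of a finite simple group is much smaller than $A^3$, unless a subgroup stands in the way. In bounded rank this principle is a theorem. In unbounded rank, the general growth results allow $A$ to be replaced by its conjugates. These are the skew-product theorems with which Gill, Lifshitz, Pyber, and Szab\'o~\cite{GLPS} and Lifshitz~\cite{Lif} proved the Liebeck--Nikolov--Shalev conjecture. In this paper we establish the principle itself, without conjugation, for polynomially large subsets of all finite simple groups of Lie type.

\subsection{Growth in finite groups}

We write $A^m$ for the set of products of $m$ elements of $A$, and we call the least $m$ with $A^m=G$ the \emph{covering number} of $A$. Following Helfgott's work on $SL_2(\F_p)$~\cite{Hel}, Breuillard, Green, and Tao~\cite{BGT} and Pyber and Szab\'o~\cite{PS} proved that a generating set of a simple group of Lie type of rank $r$ satisfies $|A^3|\ge\min(|A|^{1+c},|G|)$, where $c=c(r)>0$. Explicit dependence on $r$ was obtained by Bajpai, Dona, and Helfgott~\cite{BDH}.

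The constant must tend to $0$ with $r$, even for very large sets. For example, let $A\subseteq SL_{2m}(\F_q)$ consist of the block diagonal subgroup $SL_m\times SL_m$ and of one elementary matrix from each off-diagonal block. This is a generating set of size about $|G|^{1/2}$, yet $|A^3|\le q^{O(m)}|A|$.

Pyber and Szab\'o~\cite{PS2} raised the problem of describing sets of small growth in linear groups with bounds independent of the dimension. Evra, Kindler, and Lifshitz~\cite{EKL} took a first step for $SL_n(\F_q)$, which is informative for sets of size at least $|G|^{1-c}$ with $c$ a small constant. The recent structure theorem~\cite{QS} holds in all groups, but its bounds are quasipolynomial in the tripling constant, so it gives no information when that constant is a fixed power of $|G|$.

\subsection{Decomposing a group as a power of a set}

Extending the theorem of Liebeck and Shalev~\cite{LS} on normal sets, Liebeck, Nikolov, and Shalev~\cite{LNS} conjectured that a finite simple group $G$ is a product of $O(\log|G|/\log|A|)$ conjugates of any subset $A$ with $|A|\ge2$. The case $|A|\ge|G|^{\eta}$ was settled in~\cite{GLPS} and the general case in~\cite{Lif}. Conjugation is unavoidable here, since $A$ may lie in a subgroup or close to one.

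We say that a probability measure $\mu$ on $G$ is \emph{$\eta$-spread} if
\[
\mu(xH)\le [G:H]^{-\eta}\qquad\text{for all subgroups $H\le G$ and all $x\in G$.}
\]
The case $H=1$ forces the support to have size at least $|G|^\eta$, which is the hypothesis of~\cite{GLPS}. Once the same is asked of the other subgroups, no conjugation is needed.

\begin{thm}\label{thm:cover}
For every $\eta>0$ there exists $m$, such that the following holds. Let $G$ be a finite simple group of Lie type, and let $A=A^{-1}\subseteq G$ support an $\eta$-spread measure. Then $A^m=G$.
\end{thm}

In particular, the diameter of a Cayley graph is bounded by a constant times the time its random walk needs to escape from subgroups.

\begin{corollary}
Let $S$ be a symmetric subset of a finite simple group of Lie type $G$. If the random walk driven by $S$ is $\eta$-spread after $t$ steps, then the Cayley graph of $(G,S)$ has diameter at most $m(\eta)t$.
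\end{corollary}

In bounded rank, reductions of this kind are the core of the Bourgain--Gamburd method~\cite{BG,BGGT}.

\subsection{A product theorem in unbounded rank}

Theorem~\ref{thm:cover} is deduced from the following result, which is the main theorem of the paper.

\begin{thm}\label{thm:product}
For every $\eta>0$ there exists $\eps>0$, such that the following holds. Let $G$ be a finite simple group of Lie type, and let $A\subseteq G$ be nonempty with $|A|\le|G|^{1-\eta}$. Then either
\[
|A^3|\ge|G|^{\eps}|A|,
\]
or there exist a subgroup $H$ of index at least $|G|^{\eps}$ and $x\in G$ with
\[
|A\cap xH|>[G:H]^{-\eta}|A|.
\]
\end{thm}

The theorem covers all types and all finite fields with a single constant. It has content only for $|A|\ge|G|^\eta$, since otherwise one may take $H=1$. It therefore does not settle Babai's diameter conjecture, for which small sets must also be made to grow. We do not treat alternating groups, and we do not compute $\eps$.

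\subsection{Method}

The bounded rank proofs use algebraic geometry, and their losses grow with the dimension. We replace it by additive combinatorics in the matrix algebra. Gowers, Green, Manners, and Tao~\cite{GGMT,GGMT2} proved the polynomial Freiman--Ruzsa conjecture in $\F_p^N$, with an exponent that has to depend on $p$. We show that the dependence disappears when all sums of dilates are small.

\begin{thm}\label{thm:pfr}
There exists an absolute constant $C$, such that the following holds. Let $p$ be a prime, and let $R\subseteq\F_p^N$ be a nonempty set with $|R+\lambda R|\le K|R|$ for all $\lambda\in\F_p$. Then there is a subspace $M$ with $|M|\le K^C|R|$, one of whose cosets contains at least $K^{-C}|R|$ elements of $R$.
\end{thm}

Suppose that $A$ is a counterexample to Theorem~\ref{thm:product} in a classical group of large rank. Then $A$ is an approximate group that is irreducible in an approximate sense. We first prove an analogue of Burnside's theorem: short sums of short words in $A$ fill out the matrix algebra, on the logarithmic scale. It follows that $A$ is almost transitive on suitable tuples of vectors, and that fixing such a tuple forces almost no further vectors to be fixed.

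The stabilizer of the tuple is again irreducible, so we can continue until we reach a subspace $U$ whose pointwise stabilizer is negligible. The setwise stabilizer of $U$ then looks like the full isometry group of $U$. Its many commuting subgroups yield elements of small support, and products of their conjugates show that $|A|=|G|^{1-o(1)}$.

The comparison of setwise and pointwise stabilizers is inspired by Helfgott and Seress~\cite{HS}, and the use of logarithmic size in an ultraproduct follows Hrushovski~\cite{Hru}.

\section{Preliminaries}

\subsection{Results that we use}

We use Ruzsa's triangle inequality and the Pl\"unnecke--Ruzsa inequalities freely (see~\cite{TV}), along with the following facts. The letters $c,C$ denote positive constants, which are absolute unless stated otherwise.

\begin{fact}[\cite{BGT,PS}]\label{f:bounded}
A generating set of a finite simple group of Lie type of rank $r$ satisfies $|A^3|\ge\min(|A|^{1+c(r)},|G|)$.
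\end{fact}

\begin{fact}[\cite{LaS,Gow,NP}]\label{f:gowers}
In a finite quasisimple group of Lie type of rank $r$ over $\F_q$, every proper subgroup has index at least $q^{cr}$, and the cube of every subset of density at least $q^{-cr}$ is the whole group.
\end{fact}

\begin{fact}[{\cite[Theorem 1.2]{EKL}}]\label{f:ekl}
If $B\subseteq SL_n(\F_q)$ has density at least $q^{-\delta n^2}$, then $BB^{-1}BB^{-1}$ contains a conjugate of the standard subgroup $SL_{n-t}(\F_q)$ for some $t\le C\delta n$.
\end{fact}

The next fact is the linear bound on slice rank in terms of analytic rank. It is due to~\cite{AKZ,CM}; see~\cite[Theorem 1.2]{Lam} for all finite fields.

\begin{fact}\label{f:slice}
Let $\beta\colon M\times M\to N$ be a bilinear map over $\F_p$ that vanishes on at least a $p^{-r}$ fraction of the pairs, where $r\ge1$. Then $\beta(M',M')\subseteq N'$ for some $M'\le M$ of codimension at most $Cr$ and some $N'\le N$ of dimension at most $Cr$.
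\end{fact}

\begin{fact}[Balog--Szemer\'edi--Gowers, see~\cite{TV}]\label{f:bsg}
Let $P_1,P_2$ be subsets of an abelian group of size at most $KN$, where $K\ge2$. Suppose that at least $N^2/K$ pairs in $P_1\times P_2$ have their sums in a set of size $KN$. Then some $D\subseteq P_1$ satisfies $|D|\ge K^{-C}N$ and $|D+D|\le K^CN$.
\end{fact}

\subsection{Classical groups and limits}

Let $V$ be a space of dimension $n$ over a finite field $F$ of characteristic $p$, equipped with a nondegenerate form. We allow the form to be Hermitian, alternating, or symmetric with $p$ odd, and in these cases $V_1=V$ is the only \emph{component} of $V$. To include the linear groups, we also allow $V=V_1\oplus V_2$ with $V_2=V_1^*$ and the natural symmetric form. Its components are $V_1$ and $V_2$.

A \emph{subspace} of $V$ always means a sum of subspaces of the components, and $\Hom(Y,W)$ consists of the linear maps that respect the components. We write $\cM=\Hom(V,V)$, and $I=I(V)\subseteq\cM$ for the isometry group. It acts faithfully on each component. For $g\in I$ we have $\ker(g-1)=\im(g-1)^\perp$, and $\im(g-1)$ is \emph{balanced}, meaning that it has the same dimension in each component. We put $\rad U=U\cap U^\perp$.

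An \emph{operator} is a semilinear map $T\colon V_i\to V_j$ between two components. The group $I$ acts on operators by conjugation. Operators are added only when they have the same $i,j$ and the same field automorphism. The \emph{scalar} operators are $0$ and, for linear maps with $i=j$, the multiples of the identity.

\subsubsection*{Limit notation}
We fix a nonprincipal ultrafilter and a sequence of spaces $V$ with $n\to\infty$. The field may vary arbitrarily. From now until Section~\ref{sec:cover}, and except in Section~\ref{sec:pfr}, all sets, scalars, subspaces, and maps are sequences of such objects, taken modulo the ultrafilter. Real parameters and the exponents in $A^k$ are fixed numbers. We write
\[
\ell(X)=\lim\frac{\log|X|}{\log|\cM|},\qquad \dim Y=\lim\frac{\dim_FY}{n},\qquad \rk T=\dim\im T,
\]
with limits along the ultrafilter, and $\dist(W,W')=\dim(W+W')-\dim(W\cap W')$. A set defined by an inequality between such quantities is defined at each index separately. The extrema that we use are attained, by a diagonal argument.

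Since $|\cM|=|V_1|^n$, we have the following elementary counts, which we use without comment.
\begin{itemize}
\item $\ell(\Hom(Y,W))\le2\dim Y\dim W$, and it equals $\dim Y\dim W$ if $W$ is balanced. The subspaces of $Y$ form a set with $\ell\le2(\dim Y)^2$.
\item The subspaces of dimension $s$ form a set with $\ell\le s(1-s)$, and those within distance $\delta$ of a given one form a set with $\ell\le\delta$.
\item The maps or operators of rank at most $\delta$ form a set with $\ell\le2\delta$.
\item $\ell(I(U))=(\dim U)^2/2$ for nondegenerate $U$. In particular $\ell(I)=1/2$.
\end{itemize}

\subsection{Approximate groups}

An \emph{approximate group} is a symmetric set $1\in A\subseteq I$ with $\ell(A^3)=\ell(A)$. We write $\Gamma=\bigcup_kA^k$ for the group that it generates in the ultraproduct. The \emph{deficiency} of a set $T\subseteq A^k$ is $\df T=\ell(A)-\ell(T)$. If $\omega$ is a point in an $I$-set, with stabilizer $I_\omega$, we put
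\[
\orb(\omega)=\ell(A\omega),\qquad A_\omega=A^2\cap I_\omega .
\]

\begin{lem}\label{lem:basic}
Let $A$ be an approximate group, let $k\ge1$, and let $T\subseteq A^k$ be nonempty.
\begin{enumerate}
\item $\ell(A^k)=\ell(A)$, $\ell(A^k\omega)=\orb(\omega)$, and $\ell(A^{k+1}\cap I_\omega)=\ell(A)-\orb(\omega)$.
\item $\orb(g\omega)=\orb(\omega)$ for $g\in\Gamma$. The set $A_\omega$ is an approximate group, and $\ell(A_\omega\omega')=\orb(\omega,\omega')-\orb(\omega)$.
\item $\orb(\omega)\le\ell(T\omega)+\df T$.
\item There is a set $1\in S\subseteq A^{2k}$ with $\df S\le\df T$, such that $\df(T\cap hT)\le2\df T$ for all $h\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
The first equality follows from Ruzsa's triangle inequality. The rest of (1) follows from $|A^k\omega||A^l\cap I_\omega|\le|A^{k+l}|$ and $|A\omega||A^2\cap I_\omega|\ge|A|$. Parts (2) and (3) follow from (1). For (4), let $S$ consist of the $h$ with $|T\cap hT|\ge|T|^2/(2|A^{2k}|)$. Since $\sum_h|T\cap hT|=|T|^2$, we have $|S|\ge|T|/2$.
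\end{proof}

For a subspace $Y$, the notations $\orb(Y)$ and $A_Y$ refer to the action on subspaces. We write $A_{(Y)}$ for the pointwise stabilizer of $Y$ in $A^2$, and
\[
e(Y)=\ell(\{a|_Y:a\in A\}).
\]
By Lemma~\ref{lem:basic}, the function $e$ is $\Gamma$-invariant and submodular. We also have $0\le e(Y')-e(Y)\le\dim Y'-\dim Y$ for $Y\le Y'$, and
\begin{equation}\label{eq:setwise}
e(Y)\le\orb(Y)+2(\dim Y)^2 .
\end{equation}

Let $\theta>0$ and $f_\theta(Y)=\theta\dim Y-e(Y)$. Among the subspaces containing $X$ that maximize $f_\theta$, we choose one of the largest dimension and denote it by $\cl_\theta(X)$.

\begin{lem}\label{lem:closure}
Let $U=\cl_\theta(X)$.
\begin{enumerate}
\item If $Y\ge U$ and $\dim Y>\dim U$, then $e(Y)-e(U)>\theta(\dim Y-\dim U)$.
\item If $X'\le X$ and $\theta'\le\theta$, then $\cl_{\theta'}(X')$ is contained in $U$ up to dimension $0$.
\item If $g\in\Gamma$ and $gX=X$, then $\dist(gU,U)=0$.
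\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the definition. For (2), put $U'=\cl_{\theta'}(X')$. By submodularity,
\[
f_\theta(U+U')-f_\theta(U)\ge f_\theta(U')-f_\theta(U\cap U')\ge f_{\theta'}(U')-f_{\theta'}(U\cap U')\ge0,
\]
so $\dim(U+U')=\dim U$. Part (3) follows from (2), since $gU$ is another valid choice of $\cl_\theta(X)$.
\end{proof}

\subsection{Irreducibility}

For a subspace $W\le V_i$, let $\|W\|$ be the smaller of its dimension and its codimension in $V_i$. For an operator $T$, let $\|T\|$ be the minimum of $\rk(T-c)$ over scalar operators $c$. We call $A$ \emph{irreducible} if every such subspace or operator $\omega$ with $\orb(\omega)=0$ has $\|\omega\|=0$. This forces $\ell(A)>0$. Most of the paper is devoted to the following limiting form of Theorem~\ref{thm:product}.

\begin{thm}\label{thm:limit}
Every irreducible approximate group has $\ell(A)=1/2$.
\end{thm}

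\begin{lem}\label{lem:Iirr}
The group $I$ is irreducible.
\end{lem}
\begin{proof}
By Witt's theorem, $I$ is transitive on the isometric embeddings in $\Hom(Y,V)$. Choosing the images of a basis one at a time, we obtain $e(Y)\ge y-2y^2$ whenever $y=\dim Y\le1/8$.

Let $W\le V_i$ have $\orb(W)=0$ and $\dim W>0$. For $Y\le W$ we have $e(Y)\le y\dim W/\dim V_i$. Letting $y\to0$ gives $\dim W=\dim V_i$.

Let $T\colon V_i\to V_j$ have $\orb(T)=0$ and $\|T\|>0$. A semilinear map for which every vector is an eigenvector is scalar. Hence, if $Z$ is a subspace and $Tv\in Fv+Z$ for all $v\in V_i\setminus Z$, then $\|T\|\le2\dim Z$. So for small $y>0$ we can choose greedily a subspace $X\le V_i$ with $\dim X=y$ and $\dim(X+TX)=2y$. Then $2y-8y^2\le e(X+TX)\le e(X)+\orb(T)\le y$, which is false for small $y$.
\end{proof}

\section{From small sums to subspaces: the proof of Theorem~\ref{thm:pfr}}\label{sec:pfr}

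We use the entropy minimization scheme and the fibring identity of~\cite{GGMT}. The new ingredients are the restriction to dilation invariant variables, Claim~\ref{cl:equal}, and the final contradiction.

\subsection{Invariant families}

A \emph{family} $\bX=(X\mid\xi)$ is a random vector together with some side information $\xi$, and its entropy is $\HH(\bX)=\HH(X\mid\xi)$. Sums of families are formed from independent copies, and all side information is kept and conditioned on. We write $m\bX$ for the sum of $m$ independent copies.

A family is \emph{invariant} if the law of the conditional distribution of $X$ given $\xi$ is unchanged by dilations by $\F_p^\times$. For invariant families and $\lambda\ne0$, dilating a summand by $\lambda$ does not change the entropy of a sum. A linear form in independent invariant families, conditioned on other such forms, is again invariant.

We put $d[\bA;\bB]=\HH(\bA+\bB)-\frac12\HH(\bA)-\frac12\HH(\bB)$. On invariant families this is the conditional Ruzsa distance. It satisfies the triangle inequality and $|\HH(\bA)-\HH(\bB)|\le2d[\bA;\bB]$. We also have the Kaimanovich--Vershik inequality
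\[
\HH(\bA+\bB+\bX)-\HH(\bA+\bB)\le\HH(\bB+\bX)-\HH(\bB),
\]
which shows that $\HH(m\bX)$ is concave in $m$. See~\cite{GGMT} for these facts. If $(A_1,A_2)$ is independent of $(B_1,B_2)$ and $S$ is the sum of all four, then the chain rule gives the fibring identity
\begin{align}\label{eq:fibring}
d[(A_1,A_2);(B_1,B_2)]={}&d[A_1+A_2;B_1+B_2]+d[(A_1\mid A_1+A_2);(B_1\mid B_1+B_2)]\nonumber\\
&+\II(A_1+B_1:A_1+A_2\mid S).
\end{align}

\subsection{The minimizer}

Let $X_0$ be uniform on $R$, and let $\bX_0=(\lambda X_0\mid\lambda)$ for a uniform $\lambda\in\F_p^\times$. Then $d[\bX_0;\bX_0]\le\log K$. Let $\kappa>0$ be a small absolute constant, and choose invariant families $\bX,\bY$ that minimize
\[
\tau=d[\bX;\bY]+\kappa\, d[\bX;\bX_0]+\kappa\, d[\bY;\bX_0].
\]
The minimum exists by compactness, because $\tau$ is an average of its values on pairs of families of the form $(\lambda X\mid\lambda)$. Put $d=d[\bX;\bY]$. Our goal is to show that $d=0$.

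Call an invariant family \emph{near} if its distance from $\bX$ is $O(d)$. Sums of near families are near. So is a family obtained from a near one by further conditioning that lowers the entropy by $O(d)$, for example $(\bA\mid\bA+\bB)$ with $\bA,\bB$ near. We perform only boundedly many such operations, and we write $\approx$, $\lesssim$, $\gtrsim$ for relations that hold up to $O(\kappa d)$. By minimality and the triangle inequality,
\begin{equation}\label{eq:min}
d[\bA;\bB]\gtrsim d\qquad\text{for all near }\bA,\bB.
\end{equation}
For near families we write $\bA\sim\bB$ if $d[\bA;\bB]\approx d$. Suppose that $\bA_1\sim\bB_1$ and $\bA_2\sim\bB_2$, and take all four independent. Then the left side of \eqref{eq:fibring} is $\approx2d$. By \eqref{eq:min}, both distances on the right are $\approx d$ and the mutual information is $\approx0$. In particular, $\sim$ is preserved under sums.

\begin{claim}\label{cl:equal}
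If $\bA\sim\bA$, $\bA\sim\bB$, and $\bB\sim\bB$, then $\HH(\bA)\gtrsim\HH(\bB)-\frac4{31}d$.
\end{claim}
\begin{proof}
Put $\phi(a,b)=\HH(a\bA+b\bB)$. For nonzero bounded vectors $u,v$ of nonnegative integers, \eqref{eq:min} gives
\begin{equation}\label{eq:phi}
\phi(u+v)\gtrsim\tfrac12\phi(u)+\tfrac12\phi(v)+d,
\end{equation}
and this holds with $\approx$ when $u$ and $v$ have the same coordinate sum. Comparing the pair $(a+1,b-1),(a-1,b+1)$ with the pair $(a,b),(a,b)$, we see that $\phi$ is approximately affine on each line $a+b=m$. Thus $\phi(a,m-a)\approx\beta_m+a\sigma_m$, where $\beta_m=\phi(0,m)$ and $\sigma_m=(\phi(m,0)-\beta_m)/m$. Moreover, $\beta_{2m}\approx\beta_m+d$ and $\sigma_{2m}\approx\sigma_m/2$.

Now apply \eqref{eq:phi} to $u=(m-1,2)$ and $v=(0,m-1)$. We obtain
\[
(m-1)(\sigma_{m+1}-\sigma_m)\lesssim2\beta_m-\beta_{m+1}-\beta_{m-1}.
\]
The sequence $\beta_m$ is concave and nondecreasing. Summing over $32\le m\le63$ therefore yields
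\[
-\frac{\sigma_1}{64}\approx\sigma_{64}-\sigma_{32}\lesssim\frac{\beta_{32}-\beta_{31}}{31}\le\frac{\beta_{32}-\beta_{16}}{16\cdot31}\approx\frac{d}{16\cdot31}.
\]
Since $\sigma_1=\HH(\bA)-\HH(\bB)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pfr}]
Let $\bZ=\bX+\bY$. As $\bX\sim\bY$ and $\bY\sim\bX$, we have $m\bZ\sim m\bZ$ for bounded $m$, that is, $\HH(2m\bZ)\approx\HH(m\bZ)+d$. Take independent copies $Z_1,\dots,Z_4$ of $\bZ$ with sum $S$, and put $U=Z_1+Z_3$ and $W=Z_1+Z_4$. By the remarks after \eqref{eq:min}, we have $\II(U:W\mid S)\approx0$, and the family $\bP=(U\mid S)$ satisfies $\bP\sim\bP$. Also $\HH(\bP)=2\HH(2\bZ)-\HH(4\bZ)\approx\HH(2\bZ)-d$. Set
\[
\bA=(U+W\mid S),\qquad\bB=\bP+\bP,
\]
so that $\HH(\bB)\approx\HH(2\bZ)$. Note that
\[
U+W=S+(Z_1-Z_2).
\]
Thus $\bA$ is a translate of $(Z_1-Z_2\mid S)$, and $\HH(\bA)\ge\HH(U\mid W,S)\approx\HH(\bP)$. Hence $\bA$ is near. The family $(U\mid U+W,S)$ is near too, as its entropy is $\approx2\HH(\bP)-\HH(\bA)$.

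Consider two families of pairs: $((U,W)\mid S)$, and a pair of independent copies of $\bP$. Each has entropy $\approx2\HH(\bP)$ and has both marginals equal to $\bP$. By subadditivity of entropy, their distances from themselves and from each other are $\lesssim2d$. Now \eqref{eq:fibring} and \eqref{eq:min} give $\bA\sim\bA$, $\bA\sim\bB$, and $\bB\sim\bB$. By Claim~\ref{cl:equal},
\[
\II(Z_1-Z_2:S)=\HH(2\bZ)-\HH(\bA)\lesssim\tfrac4{31}d .
\]
The vector $Z_1+Z_1$ is a dilate of $Z_1$ (or is zero, if $p=2$). So invariance gives
\[
\HH(3\bZ)\ge\HH(Z_1+Z_1+Z_3+Z_4)\ge\HH(S\mid Z_1-Z_2)\gtrsim\HH(4\bZ)-\tfrac4{31}d .
\]
On the other hand, concavity gives $\HH(4\bZ)-\HH(3\bZ)\ge\frac14(\HH(8\bZ)-\HH(4\bZ))\approx d/4$. As $4/31<1/4$, this forces $d=0$, provided that $\kappa$ is sufficiently small.

Since $d=0$, each conditional distribution in $\bX$ is uniform on a coset of a subspace (see~\cite{GGMT}). As $\tau\le3\log K$, one of these subspaces $M$ has its uniform distribution within Ruzsa distance $3\kappa^{-1}\log K$ of $X_0$. Then $\log|M|-\log|R|$ and $\HH(X_0\bmod M)$ are both at most $6\kappa^{-1}\log K$, which completes the proof.
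\end{proof}

\subsection{From subspaces to subalgebras}

In the next lemma all dimensions are ordinary dimensions over $\F_p$. Its proof is a linear version of Kemperman's transform~\cite{Kem}.

\begin{lem}\label{lem:algebra}
Let $M$ be a subspace of a finite unital $\F_p$-algebra, and suppose that $xy\in M$ for at least a $p^{-r}$ fraction of the pairs $x,y\in M$, where $r\ge1$. Then there is a unital subalgebra $\cA$, such that $M\cap\cA$ has codimension $O(r)$ in both $M$ and $\cA$.
\end{lem}
\begin{proof}
Apply Fact~\ref{f:slice} to multiplication modulo $M$, and adjoin $1$. We obtain subspaces $1\in M'\le N$ with $M\le N$, $M'M'\subseteq N$, and $\dim N/M'=O(r)$, where $M'$ is contained in $M+\F_p1$.

Among the pairs of subspaces $X,Y$ containing $1$ with $XY\subseteq N$, choose one that maximizes $\dim X+\dim Y$, and subject to this maximizes $\dim X$. Then $X,Y\le N$, and $\cA=X\cap Y$ has codimension $O(r)$ in $N$. Let $z\in\cA$. The two pairs
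\[
(X+Xz,\ \{y\in Y:zy\in Y\}),\qquad(\{x\in X:xz\in X\},\ Y+zY)
\]
are admissible. Their dimensions differ from those of $(X,Y)$ by $(a,-b)$ and $(-a,b)$, for some $a,b\ge0$. The first maximality gives $a=b$, and the second gives $a=0$. So $Xz\subseteq X$ and $zY\subseteq Y$ for all $z\in\cA$, and hence $\cA$ is a subalgebra.
\end{proof}

\section{Quantitative irreducibility}

In this section we turn irreducibility into estimates whose constants depend only on a lower bound for $\ell(A)$. This uniformity is what will allow us to pass to stabilizers many times.

\begin{lem}\label{lem:slope}
If $A$ is irreducible, then $e(Y)\ge\ell(A)\dim Y$ for every subspace $Y$.
\end{lem}
\begin{proof}
Let $\theta=\ell(A)$ and $U=\cl_\theta(0)$. By Lemma~\ref{lem:closure} we have $\orb(U)=0$. So either $\dim U=0$, or $U$ contains a component up to dimension $0$, in which case $e(U)=\ell(A)$. In both cases $f_\theta(U)\le0$, and therefore $f_\theta\le0$ everywhere.
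\end{proof}

\subsection{Two auxiliary lemmas}

\begin{lem}\label{lem:few}
Let $A$ be any approximate group, let $0<\theta\le1$, and put $W=\cl_\theta(0)$ and $b=\lceil3/\theta\rceil$. Let $r>0$, and let $T_1,\dots,T_b\colon V_i\to V_j$ be operators with the same field automorphism and with $\orb(T_l)\le r/b^2$. Then some nontrivial linear combination of them has rank at most $r$ modulo $W$.
\end{lem}
\begin{proof}
Suppose not. Let $Z\ge W$ satisfy $\dim Z-\dim W\le r$. For each of the fewer than $|F|^b$ nontrivial combinations $T$, the subspace $T^{-1}(Z)$ has positive codimension in $V_i$. These subspaces cannot cover $V_i$, so there is a vector $v$ for which $T_1v,\dots,T_bv$ are independent modulo $Z$. Choosing such vectors successively, we obtain $X$ of dimension $r/b$, such that $Z=W+\sum_lT_lX$ has dimension $\dim W+r$. Then
\[
e(Z)-e(W)\le\dim X+\sum_l\orb(T_l)\le2r/b<\theta r,
\]
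contrary to Lemma~\ref{lem:closure}.
\end{proof}

The following is a continuous version of the theorem of Schlichting and Bergman--Lenstra~\cite{BL}. In it, subspaces are arbitrary, and dimensions are still divided by $n$.

\begin{lem}\label{lem:fixed}
Let $P$ be an $F$-space with $\dim P\le2$, and let $\Gamma'$ be any group of linear automorphisms of $P$ in the ultraproduct. Suppose that $\dist(gW,W)\le\delta$ for all $g\in\Gamma'$. Then there is a subspace $W'$ with $\dist(W,W')\le9\delta$ and $\dist(gW',W')=0$ for all $g\in\Gamma'$.
\end{lem}
\begin{proof}
At each index consider the real filtrations of $P$, that is, the functions $\phi\colon P\setminus\{0\}\to\mathbb R$ for which all the sets $\{\phi\ge s\}\cup\{0\}$ are subspaces. Any two filtrations have a common adapted basis $(v_l)$, and we define their squared distance as $\frac1n\sum_l(\phi(v_l)-\phi'(v_l))^2$. This is the product of a line with the Euclidean cone over the spherical building of $P$, so it is a CAT(0) space. Subspaces correspond to $\{0,1\}$-valued filtrations, and for them the squared distance is $\dist$.

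The ultralimit based at $\phi=0$ is a complete CAT(0) space. The circumcenter $\phi$ of the orbit of $W$ is fixed by $\Gamma'$, and it lies within $\sqrt\delta$ of $W$ (see~\cite[Part II]{BH}). Choose $s\in[1/3,2/3]$ that is not an atom of the limiting distribution of the values $\phi(v_l)$, and put $W'=\{\phi\ge s\}\cup\{0\}$. Both conclusions follow from Markov's inequality in a common adapted basis.
\end{proof}

\subsection{Large orbits or triviality}

\begin{lem}\label{lem:gap}
For all $\alpha,\delta>0$ there exists $\eps>0$, such that the following holds. Let $A$ be irreducible with $\ell(A)\ge\alpha$, and let $\omega$ be an operator or a subspace of a component. If $\orb(\omega)\le\eps$, then $\|\omega\|\le\delta$.
\end{lem}
\begin{proof}
We begin with an operator $T\colon V_i\to V_j$, and we assume that $\delta<1/10$. Let $b=\lceil6/\alpha\rceil$. Let $b(r)$ be the largest size of a list of $\Gamma$-conjugates of $T$ all of whose nontrivial combinations have rank greater than $r$. By Lemma~\ref{lem:slope}, $\cl_{\alpha/2}(0)$ has dimension $0$, so Lemma~\ref{lem:few} gives $b(r)<b$ for $r\ge b^2\eps$. If $\eps$ is small, there is therefore some $0<r\le\delta/2$ with $b(r)=b(r/10)$.

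Let $\mathcal S$ be the span of a list realizing $b(r)$. Every conjugate of $T$ is within rank $r/10$ of an element of $\mathcal S$, while distinct elements of $\mathcal S$ differ by rank greater than $r$. So two conjugates differ by rank at most $r/5$ or at least $4r/5$. Consequently,
\[
\Gamma'=\{g\in\Gamma:\rk(gTg^{-1}-T)\le r/5\}
\]
is a group. Since $|\mathcal S|\le|F|^b$, the pigeonhole principle shows that $\Gamma'$ contains a subset of $A^2$ of deficiency $0$.

The graph of $T$ is a subspace of $V_i\oplus V_j$, once the scalars on $V_j$ are twisted by the automorphism of $T$. Lemma~\ref{lem:fixed} gives a subspace $Z$ within distance $4r$ of it, which $\Gamma'$ moves by distance $0$. By Lemma~\ref{lem:basic}(3), both $Z\cap V_j$ and the projection of $Z$ to $V_i$ have $\orb=0$. By irreducibility, the first has dimension $0$ and the second has codimension $0$. So $Z$ is at distance $0$ from the graph of an operator $T'$, and $\orb(T')=0$. Thus $\|T'\|=0$ and $\|T\|\le\rk(T-T')\le2r\le\delta$.

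We now turn to a subspace $W\le V_i$. By \eqref{eq:setwise} and Lemma~\ref{lem:slope},
\begin{equation}\label{eq:small}
\dim Y\le\alpha/4\quad\Longrightarrow\quad\dim Y\le2\orb(Y)/\alpha .
\end{equation}
Applying this to $W$ and to its annihilator in the dual component, we see that it suffices to exclude $\|W\|\ge\alpha/4$. Suppose that this holds. Put $L=\lceil8/\alpha\rceil+1$, let $\gamma$ be small in terms of $\alpha$, and let $\eps$ be small in terms of $\gamma$.

Let $z_k$ be the least dimension, among those that are at least $\alpha/4$, of a subspace of $V_i$ with $\orb\le L^k\eps$. Choose $k\le1/\gamma$ with $z_k-z_{k+1}\le\gamma$, and let $Z$ realize $z_k$. Then $\|Z\|\ge\alpha/4$. If $Y$ is a sum of fewer than $L$ translates of $Z$ and $g\in\Gamma$, then $\orb(Y\cap gZ)\le L^{k+1}\eps$. By \eqref{eq:small} and the choice of $k$, the dimension of $Y\cap gZ$ is either at most $\gamma$ or at least $\dim Z-\gamma$.

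Starting from $Z_1=Z$, add translates $Z_2,Z_3,\dots$ to the sum as long as the first alternative is available. We stop with fewer than $L$ translates, and their sum $Y$ contains every translate of $Z$ up to dimension $\gamma$. Hence $\dist(gY,Y)\le2L\gamma$ for all $g\in\Gamma$. By Lemma~\ref{lem:fixed} and irreducibility, $Y$ has codimension $O(L\gamma)$ in $V_i$.

Put $Y'=Z_2+Z_3+\cdots$, so that $\dim(Z\cap Y')\le L\gamma$. Let $T$ be a projection of $V_i$ onto $Z$ that vanishes on a complement of $Z\cap Y'$ in $Y'$. An element preserving $Z$ and $Y'$ changes $T$ by rank $O(L\gamma)$, so $\orb(T)\le L^{k+1}\eps+O(L\gamma)$. But $\|T\|=\|Z\|\ge\alpha/4$, which contradicts the first part of the proof.
\end{proof}

\subsection{Escape from subspaces}

The pigeonhole argument in the next proof is in the spirit of Sanders~\cite{San}.

\begin{lem}\label{lem:escape}
For all $\alpha,\delta>0$ there exists $\eps>0$, such that the following holds. Let $A$ be irreducible with $\ell(A)\ge\alpha$, and let $k\ge1$. Let $Y$ be a subspace of dimension $y>0$, and let $W$ be a subspace that has codimension at least $\delta$ in every component that $Y$ meets.
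\begin{enumerate}
\item If $Y$ lies in one component, then every $T\subseteq A^k$ with $TY\subseteq W$ has $\df T\ge\eps y$.
\item If $y\le\eps\gamma/8$, then the set of $a\in A^k$ with $\dim(aY\cap W)\ge\gamma y$ has deficiency at least $\eps\gamma y/4$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that (1) fails for $Y\le V_i$. Let $\zeta$ be small in terms of $\alpha,\delta$, and let $\eps$ be small in terms of $\zeta$. Let $w_l$ be the least dimension of a subspace of $V_i$ into which $Y$ is mapped by a subset of $A^k$ of deficiency at most $2^l\eps y$. Choose $l\le1/\zeta$ with $w_l-w_{l+1}\le\zeta$, and let $W'$ and $T$ realize $w_l$.

Take $S$ as in Lemma~\ref{lem:basic}(4). For $h\in S$ the set $T\cap hT$ maps $Y$ into $W'\cap hW'$, so $\dist(hW',W')\le2\zeta$. Hence $\orb(W')\le2\zeta+2^l\eps y$. Since $W'$ has codimension at least $\delta$ in $V_i$, Lemma~\ref{lem:gap} gives $\dim W'\le\alpha/4$. But then $e(Y)\le2y\dim W'+2^l\eps y<\alpha y$, contrary to Lemma~\ref{lem:slope}.

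In (2), each such $a$ maps some subspace $Y'\le Y\cap V_i$ of dimension $\gamma y/2$ into $W$. By (1) and a union bound over $Y'$, the deficiency is at least $\eps\gamma y/2-2y^2$.
\end{proof}

\section{From irreducibility to additive growth}

\subsection{An approximate Burnside theorem}

For $1\in S\subseteq I$, let $R_k(S)\subseteq\cM$ be the set of sums of at most $k$ terms $\pm s$ with $s\in S^k$.

\begin{prop}\label{prop:burnside}
For all $\alpha,\delta>0$ there exist $k$ and $\eps>0$, such that the following holds. Let $A$ be irreducible with $\ell(A)\ge\alpha$, and let $S\ni1$ be a subset of a power of $A$ with $\df S\le\eps$. Then $\ell(R_k(S))\ge1-\delta$.
\end{prop}
\begin{proof}
We choose $\delta_1,\delta_2,y,1/L,\eps$ in this order, each sufficiently small in terms of $\alpha,\delta$ and its predecessors. Write $R_j=R_j(S)$. By the pigeonhole principle there is a bounded $k\ge2$, such that $R=R_k$ satisfies
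\begin{equation}\label{eq:ring}
\ell(R_{Lk^2})\le\ell(R)+\delta_2 .
\end{equation}

\medskip\noindent\emph{Step 1: all sums of dilates are small.}
Put $f(\lambda)=\ell(R+\lambda R)-\ell(R)$. We claim that $f(\lambda)\le2\delta_2$ for all $\lambda\in\F_p$. If $p<L$, this follows from \eqref{eq:ring}, so assume that $p\ge L$. We have $f(0)=0$, and Ruzsa's triangle inequality gives $f(\lambda+1)\le f(\lambda)+\delta_2$. By considering the least $\lambda$ that exceeds a given threshold at each index, it suffices to prove that
\[
f(\lambda)\le\alpha/3\quad\Longrightarrow\quad f(\lambda)\le2\delta_2 .
\]
This gap argument follows the proof of the sum-product theorem in~\cite{BKT}, with extra work to avoid zero divisors.

Let $J=\{x\in R+R:\lambda x\in R+R\}$. By pigeonholing, $\ell(J)\ge\ell(R)-f(\lambda)$. Let $\pi$ denote restriction to a component $V_i$. We have $|J|\le|\pi J||R_{4k}\cap\ker\pi|$ and $|R_{4k}\cap\ker\pi||S|\le|R_{5k}|$. Hence $\ell(\pi J)\ge\ell(S)-f(\lambda)-\delta_2\ge\alpha/2$, and so some $x_i\in J$ has rank at least $\alpha/4$ on $V_i$.

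We now build an almost invertible $z\in\cM$, starting from $z=0$. Suppose that $\dim\ker z>\delta_2$. Choose a component $V_i$ in which the kernel has dimension at least $\delta_2/2$, and a subspace $Y\le V_i\cap\ker z$ of dimension $y$. Apply Lemma~\ref{lem:escape}(2) with $\gamma=1/4$ twice. We first find $h'\in S$ with $\dim(x_ih'Y)\ge3y/4$, and then $h\in S$ such that $hx_ih'Y$ has dimension at least $y/2$ modulo $\im z$. The pencil $z+t\,hx_ih'$ therefore has generic rank at least $\rk z+y/2$.

A maximal nonzero minor of the pencil is a polynomial in $t$ of degree at most $n$, and at each $t$ it vanishes to order at least the drop in rank. So for some integer $1\le t\le\lceil4/y\rceil$ the rank is at least $\rk z+y/4$. We replace $z$ by this element and repeat.

After at most $4/y$ rounds we have $\dim\ker z\le\delta_2$, and both $z$ and $\lambda z$ lie in $R_{O(k/y^2)}$. Thus $(R+\lambda R)z\subseteq R_{Lk^2}$. The kernel of right multiplication by $z$ has $\ell\le\delta_2$, so $f(\lambda)\le2\delta_2$, as claimed.

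\medskip\noindent\emph{Step 2: a genuine algebra.}
Say that an additive subgroup of $\cM$ \emph{absorbs} a set if the cosets meeting that set form a collection with $\ell=O(\delta_2)$. Theorem~\ref{thm:pfr} gives an $\F_p$-subspace $M$, such that both $M$ and $D=M\cap(R+R)$ have $\ell=\ell(R)+O(\delta_2)$. The set $R_{4k^2}$ meets at most $|R_{4k^2}+D|/|D|$ cosets of $M$, so $M$ absorbs it by \eqref{eq:ring}.

In particular $M$ absorbs $DD$. So the bilinear map $M\times M\to\cM/M$ takes some value on a $|\cM|^{-O(\delta_2)}$ fraction of the pairs. Its most frequent value is $0$, and hence Lemma~\ref{lem:algebra} applies. We obtain a unital $\F_p$-subalgebra $\cA$ that absorbs $R_{4k^2}$, with $\ell(\cA)\le\ell(R)+O(\delta_2)$. It remains to show that $\ell(\cA)\ge1-O(\delta_1)$.

\medskip\noindent\emph{Step 3: the algebra is almost everything.}
We use the following observation.
\begin{quote}
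$(*)$ If an additive subgroup $\mathcal B$ absorbs $S$, and $Y\le V_i$ has dimension at least $\delta_1$, then the $F$-span of $\mathcal BY$ has codimension at most $2\delta_1$ in $V_i$.
\end{quote}
Indeed, we may assume that $\dim Y=\delta_1$. Some coset $s_0+\mathcal B$ contains a subset of $S$ of deficiency $O(\delta_2)$, and this subset maps $Y$ into $s_0Y+\mathrm{span}(\mathcal BY)$. By Lemma~\ref{lem:escape}(1), the latter has codimension less than $\delta_1$.

Take a composition series of $V_i$ by $\cA$-invariant $F$-subspaces. By $(*)$, it has a factor $P_i=W_i'/W_i$ with $\dim W_i\le\delta_1$ and with $W_i'$ of codimension at most $2\delta_1$. If $\cA$ induces all of $\prod_i\End_F(P_i)$, we are done. Suppose that it does not.

As an $\cA$-module, $P_i$ is the sum of the $F^\times$-multiples of a simple submodule, so $\bigoplus P_i$ is semisimple. By the double centralizer theorem, the $\F_p$-linear commutant of $\cA$ on it is larger than $\prod_iF$. This commutant is closed under multiplication by $\prod_iF$ on either side, so it is spanned by semilinear maps $P_i\to P_j$. One of these, say $T$, is not scalar. By simplicity, $T-c$ is bijective for every scalar operator $c$. Lift $T$ to an operator $V_i\to V_j$ with $TW_i\le W_j$ and $TW_i'\le W_j'$. Then $\|T\|\ge1/4$.

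Let $s\in S$ and $\mathcal B=\{x\in\cA:sx\in\cA\}$. Since $\cA$ absorbs both $S$ and $sS$, the subgroup $\mathcal B$ absorbs $S$. For $x\in\mathcal B$ and $v\in W_i'$ we have
\[
Tsxv\equiv sxTv\equiv sTxv\pmod{W_j+sW_j}.
\]
By $(*)$, it follows that $\rk(Ts-sT)\le4\delta_1$. Therefore $\orb(T)\le8\delta_1+\eps$, which contradicts Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Additive structure in an orbit forces transitivity}

\begin{lem}\label{lem:orbit}
For all $\alpha,\gamma>0$ there exists $\eps>0$, such that the following holds. Let $A$ be irreducible with $\ell(A)\ge\alpha$, let $0<y=\dim Y\le\eps$, and let $B_1,B_2\in\Hom(Y,V)$ be injective. Suppose that $\cE\subseteq AB_1\times AB_2$ and $h\in\mathbb R$ satisfy
\[
\ell(\cE)\ge2h-\eps y,\qquad e(B_iY)\le h+\eps y,\qquad\ell(\{z_1+z_2:(z_1,z_2)\in\cE\})\le h+\eps y .
\]
Then $h\ge(1-\gamma)y$.
\end{lem}
\begin{proof}
Put $\beta=\gamma/3$. By Fact~\ref{f:bsg} there is $D\subseteq AB_1$, such that $\ell(D)$, $\ell(D+D)$, and $e(B_1Y)$ all equal $h+O(\eps y)$. The set $T=\{a\in A^3:aB_1\in D\}$ has deficiency $O(\eps y)$. Let $S$ be given by Lemma~\ref{lem:basic}(4). For $s\in S$ we have $D\cap sD\supseteq(T\cap sT)B_1$, so $\ell(D\cap sD)\ge h-O(\eps y)$. By Ruzsa's triangle inequality, $\ell(D-sD)\le h+O(\eps y)$.

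Let $R=R_k(S)$, where $k$ is given by Proposition~\ref{prop:burnside} for $\delta=\alpha\beta/8$. The triangle and Pl\"unnecke--Ruzsa inequalities give $\ell(D+xD)\le h+O_k(\eps y)$ for all $x\in R$. By Cauchy--Schwarz, for each $x\in R$ the solutions of
\begin{equation}\label{eq:energy}
z_1-z_2=x(z-z'),\qquad z_1,z_2,z,z'\in D,
\end{equation}
form a set with $\ell\ge3h-O_k(\eps y)$.

We bound this count from above after passing to a global restriction of $R$, as in~\cite{EKL}. Choose a subspace $Q$ and a set $R'\subseteq R$ whose elements agree on $Q$, so as to maximize $|R'||\Hom(Q,V)|^{1-\beta}$. Since $\ell(R)\ge1-\delta$ and $\ell(R')\le1-\dim Q$, we have $\dim Q\le\delta/\beta=\alpha/8$. By maximality, if $v\in\Hom(Y,V)$ has rank $u$ modulo $Q$, then $xv$ takes any given value for at most a $|\cM|^{-(1-\beta)u+o(1)}$ fraction of the $x\in R'$.

Call a pair $(z,z')$ \emph{degenerate} if $z-z'$ maps some $Y'\le Y$ of dimension $\beta y$ into $Q$. Given $z'$, we count such $z$ by choosing $Y'$, then $z|_{Y'}$, and then $z$. By Lemmas~\ref{lem:basic} and~\ref{lem:slope}, they form a set with
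\[
\ell\le2y^2+2\beta y\dim Q+e(B_1Y)-\alpha\beta y\le h-\alpha\beta y/2 .
\]
So degenerate pairs contribute at most $3h-\alpha\beta y/2+O(\eps y)$ to \eqref{eq:energy}, which is negligible when $\eps$ is small. On average over $x\in R'$, the other pairs contribute at most $4h-(1-\beta)^2y+O(\eps y)$. Hence $h\ge(1-\beta)^2y-O_k(\eps y)\ge(1-\gamma)y$.
\end{proof}

\begin{corollary}\label{cor:three}
For all $\alpha,\gamma>0$ there exists $\eps>0$, such that the following holds. Let $A$ be irreducible with $\ell(A)\ge\alpha$, and let $U$ be a subspace of dimension $2y$, where $0<y\le\eps$. Suppose that $Y_1,Y_2,Y_3\le U$ and $h\le e(U)/2$ satisfy
\[
\dim Y_i\ge(1-\eps)y,\qquad\dim(Y_i\cap Y_j)\le\eps y\ \ (i\ne j),\qquad e(Y_i)\le h+\eps y .
\]
Then $h\ge(1-\gamma)y$.
\end{corollary}
\begin{proof}
Shrink $Y_2$ so that it meets $Y_1$ trivially. There is a subspace $Y\le Y_3\cap(Y_1\oplus Y_2)$ of dimension at least $(1-6\eps)y$ that meets $Y_1$ and $Y_2$ trivially. Its inclusion map is $B_1+B_2$, where the $B_i\colon Y\to Y_i$ are injective. The set $\cE=\{(aB_1,aB_2):a\in A\}$ has $\ell(\cE)=e(B_1Y+B_2Y)\ge2h-12\eps y$, and its sums are the restrictions $a|_Y$. Now apply Lemma~\ref{lem:orbit} with $\gamma/2$.
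\end{proof}

\section{Elements of small support}

\subsection{Passing to a stabilizer}

\begin{lem}\label{lem:step}
For all $\alpha,\gamma>0$ there exists $t>0$, such that the following holds. If $A$ is irreducible with $\ell(A)\ge\alpha$, then there is a subspace $U$ with $t\le\dim U\le\gamma$, such that
\begin{enumerate}
\item $e(U)\ge(1-\gamma)\dim U$ and $\dim\rad U\le\gamma\dim U$;
\item the image of $A_{(U)}$ on $U^\perp/\rad U$ is irreducible.
\end{enumerate}
\end{lem}
\begin{proof}
Call a subspace $X$ \emph{regular} if $\dim\rad X=0$, and call a regular subspace of $X$ of half its dimension a \emph{half} of $X$. Every regular $X$ has three halves that pairwise meet in dimension $0$. Indeed, after discarding the radical, choose three random subspaces, each containing half of each component. Their radicals and pairwise intersections have expected size $|F|^{O(1)}$.

Let $\eps_2$ be given by Corollary~\ref{cor:three} for $\gamma$, and put $N=\lceil2/(\alpha\eps_2)\rceil$ and $\gamma_1=2^{-N}\alpha\eps_2/10$. Let $\eps_1$ be given by the corollary for $\gamma_1$. We start from a regular $X$ whose dimension is a sufficiently small positive constant. We shall pass to halves a bounded number of times, and this gives the lower bound $t$.

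First, as long as some half of $X$ has a ratio $e/\dim$ exceeding that of $X$ by more than $\eps_1$, we replace $X$ by it. This stops within $1/\eps_1$ steps. Corollary~\ref{cor:three}, applied to three halves with $h=e(X)/2$, then gives $e(X)\ge(1-\gamma_1)\dim X$.

Next, write $\overline X=\cl_{\alpha/2}(X)$. Lemma~\ref{lem:slope} and the inequality $f_{\alpha/2}(\overline X)\ge f_{\alpha/2}(X)$ give $\dim\overline X\le2\dim X/\alpha$. Since $A_{(X)}$ moves $\overline X$ by distance $0$, we also have
\begin{equation}\label{eq:cheap}
e(\overline X)\le e(X)+2(\dim\overline X)^2 .
\end{equation}
As long as some half of $X$ has a ratio $\dim\overline X/\dim X$ smaller than that of $X$ by more than $\eps_2$, we replace $X$ by it. This stops within $N$ steps, and each step at most doubles $1-e(X)/\dim X$. So at the end $e(X)\ge(1-\alpha\eps_2/10)x$, where $x=\dim X$.

Let $U=\overline X$ and $y=\dim U/2\ge x/2$. Take three halves $X_i$ as above, and put $Y_i=\overline{X_i}\cap U$. By Lemma~\ref{lem:closure}(2) and the stopping rule, $\dim Y_i\ge(1-\eps_2)y$. By \eqref{eq:cheap}, $e(Y_i)\le x/2+2x^2/\alpha^2\le e(X)/2+\eps_2y$. For $i\ne j$ we have $e(Y_i+Y_j)\ge e(X)$, so Lemma~\ref{lem:slope} and submodularity give
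\[
\alpha\dim(Y_i\cap Y_j)\le e(Y_i)+e(Y_j)-e(X)\le\alpha\eps_2x/10+4x^2/\alpha^2\le\alpha\eps_2y .
\]
Corollary~\ref{cor:three} now yields $x\ge e(X)\ge(1-\gamma)\dim U$. Since $X$ is regular, $\dim\rad U\le\dim U-x$. This proves (1).

For (2), put $V'=U^\perp/\rad U$, and continue to normalize dimensions by $n$. Let $W'\le V_i'$ have $\orb=0$ under $A_{(U)}$. Its preimage $W\le V_i$ has $\orb(W)\le\dim U$ under $A$, so Lemma~\ref{lem:gap} gives $\|W'\|\le\|W\|\le\alpha/20$. Replacing $W'$ by its annihilator if necessary, we may assume that $w=\dim W'\le\alpha/20$. Then $\dim(U+W)=\dim U+w$, while
\[
e(U+W)-e(U)\le2w\dim W\le\alpha w/2 .
\]
By Lemma~\ref{lem:closure}(1), $w=0$.

Finally, let $T'$ be an operator on $V'$ with $\orb=0$ under $A_{(U)}$, and lift it to an operator $T$ on $V$ preserving $U^\perp$ and $\rad U$. An element that fixes $U$ pointwise and fixes $T'$ changes $T$ by rank at most $2\dim U$. Hence $\orb(T)\le5\dim U$. By Lemma~\ref{lem:gap}, $\rk(T'-c)\le1/10$ for some scalar operator $c$. The image of $T'-c$ has $\orb=0$, so it has dimension $0$ by the previous paragraph.
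\end{proof}

\begin{lem}\label{lem:base}
Let $A$ be irreducible and let $0<\gamma<1$. Then there is a subspace $U$, of some dimension $s$, with
\[
\dim\rad U\le\gamma,\qquad\ell(A_{(U)})\le5\gamma,\qquad\ell(A)\ge s-s^2/2-2\gamma .
\]
\end{lem}
\begin{proof}
We construct subspaces $U_j$ and approximate groups $A_j$ preserving $U_j$, such that the image $\overline{A_j}$ of $A_j$ on $V^j=U_j^\perp/\rad U_j$ is irreducible. We start from $U_0=0$ and $A_0=A$. All sizes are normalized with respect to $V$. Put $s_j=\dim U_j$ and $v_j=\dim V^j$.

We stop if $\ell(\overline{A_j})<\gamma$. Otherwise $v_j^2\ge\gamma$, and Lemma~\ref{lem:step} applies on $V^j$ with both parameters equal to $\gamma$. It gives a subspace $U'\le V^j$. Let $U_{j+1}$ be the sum of $U_j$ and the preimage of $U'$, and let $A_{j+1}$ consist of the elements of $A_j^2$ that act trivially on $U'$. Then $\rad U_{j+1}$ is the preimage of $\rad U'$, and $V^{j+1}=U'^\perp/\rad U'$, so $\overline{A_{j+1}}$ is irreducible.

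The increments $s_{j+1}-s_j$ are bounded from below, so the process stops, at some $U=U_j$. By induction $\dim\rad U_j\le\gamma s_j$, and hence $v_j\ge1-s_j-\gamma$. Lemma~\ref{lem:step}(1) gives
\[
\ell(A_j)-\ell(A_{j+1})\ge(1-\gamma)(s_{j+1}-s_j)v_j .
\]
Summing, we get $\ell(A)\ge(1-\gamma)\int_0^s(1-x-\gamma)\,dx\ge s-s^2/2-2\gamma$.

At the last stage $A_{(U)}\subseteq A_j^2$, so its image on $V^j$ has $\ell<\gamma$. An isometry $g$ that is trivial on both $U$ and $V^j$ has $\rk(g-1)\le2\dim\rad U\le2\gamma$. Therefore $\ell(A_{(U)})\le5\gamma$.
\end{proof}

\subsection{From the setwise stabilizer to small support}

\begin{prop}\label{prop:support}
Let $A$ be irreducible and let $0<r<1$. Then there exists $z\in\Gamma$ with $0<\rk(z-1)\le10r$.
\end{prop}
\begin{proof}
Let $\alpha=\ell(A)$, and let $\eps_0\le1/10$ be given by Lemma~\ref{lem:gap} for the parameters $1/2$ and $1/10$. Define
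\[
\theta_0=1,\qquad b_j=\lceil3/\theta_j\rceil,\qquad t_j=\frac{\alpha r}{4b_j^2},\qquad\theta_{j+1}=\frac{\eps_0t_j^2}{2}.
\]
Let $N=\lceil1/r\rceil$ and $\gamma=\theta_N/23$. Take $U$ from Lemma~\ref{lem:base}, and let $J=A_U$ be its setwise stabilizer. Then $s\ge\alpha-5\gamma$ and
\[
\ell(J)\ge\ell(A)-s(1-s)\ge s^2/2-2\gamma .
\]
We use bars for the action on $\overline U=U/\rad U$. In any power of $J$, the elements acting trivially on $\overline U$ form a set with $\ell\le7\gamma$. Hence $\ell(\overline J)\ge\ell(I(\overline U))-9\gamma$.

Form the subspaces $\cl_{\theta_j}(0)$ with respect to the approximate group $J$. By Lemma~\ref{lem:closure}(2) there is $j<N$, such that $W=\cl_{\theta_j}(0)$ and $W'=\cl_{\theta_{j+1}}(0)$ satisfy $\dist(W,W')\le r$. Since $f_{\theta_{j+1}}(W')\ge0$, the restrictions of $J^2$ to $W'$ form a set with $\ell\le\theta_{j+1}$.

Write $t=t_j$, and decompose $\overline U=U_1\perp U_2$ with $\dim U_1=t$. Let $J_i$ be the set of elements of $J^2$ whose image lies in $I(U_i)$. By the pigeonhole principle,
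\[
\ell(\overline{J_i})\ge(\dim U_i)^2/2-9\gamma .
\]
So $J_2$ has deficiency at most $t+16\gamma$ in $J$. The images of $J_1$ and $J_2$ commute, so the $J_2$-conjugates of any $x\in J_1$ form a set with $\ell\le7\gamma$. By Lemma~\ref{lem:basic}(3), the orbit of $x$ under conjugation by $J$ has $\ell\le t+23\gamma\le r/b_j^2$.

Fix a component, and take a maximal list of restrictions of elements of $J_1$ to it, all of whose nontrivial combinations have rank greater than $r$ modulo $W$. By Lemma~\ref{lem:few} the list has fewer than $b_j$ members. Every restriction is within rank $r$, modulo $W$, of one of the at most $|F|^{b_j}$ elements of its span. Pigeonholing, we find $P\subseteq J_1$ with
\[
\ell(\overline P)\ge t^2/2-9\gamma-\theta_{j+1}\ge(1/2-\eps_0)t^2,
\]
such that any two elements of $P$ agree on $W'$ and differ by rank at most $4r$ modulo $W$.

Fix $x_0\in P$ and let $Q=Px_0^{-1}$. For $u\in Q$, the map $u-1$ has rank at most $4r$ modulo $W$. It vanishes on $x_0W'$, which is within distance $r$ of $W$ by Lemma~\ref{lem:closure}(3). Hence $\rk((u-1)(u'-1))\le5r$ for all $u,u'\in Q$, and so
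\[
\rk(uu'-u'u)\le10r .
\]
If one of these ranks is positive, we take $z$ to be the commutator of $u$ and $u'$.

Suppose that they all vanish, and now normalize with respect to $U_1$, so that $\ell(\overline Q)\ge1/2-\eps_0$. The $\overline Q$-conjugates of any $u\in\overline Q$ form a set with $\ell=0$. So the conjugacy class of $u$ in $I(U_1)$ has $\ell\le\eps_0$. By Lemmas~\ref{lem:Iirr} and~\ref{lem:gap}, the restriction of $u$ to the first component is within rank $1/10$ of a scalar. This gives $\ell(\overline Q)\le1/5$, a contradiction.
\end{proof}

\section{Completing the proofs}

\subsection{Growth for elements of small support}

A conjugate of an element of small support acts on a short tuple of vectors almost like a translation. This gives the additive structure required in Lemma~\ref{lem:orbit}.

\begin{lem}\label{lem:all}
Let $A$ be irreducible and let $\gamma>0$. Then $e(X)\ge(1-\gamma)\dim X$ for every subspace $X$ of sufficiently small dimension.
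\end{lem}
\begin{proof}
Let $\eps\le\gamma$ be given by Lemma~\ref{lem:orbit} for $\gamma/2$, and put $\beta=\eps/10$. By Proposition~\ref{prop:support}, choose $z\in\Gamma$ with $0<\rk(z-1)\le\beta$. Let $y>0$ be sufficiently small, and let $X$ minimize $h=e(X)$ among the subspaces of dimension $y$.

For $a,a'\in A$, consider the map $M=(z-1)a'^{-1}a|_X$ in $\Hom(X,\im(z-1))$. The subspace $\ker(z-1)$ has positive codimension in each component. So by Lemma~\ref{lem:escape}(2), we have $\dim\ker M\le\beta y$ for all pairs outside a set of positive deficiency in $A\times A$. By pigeonholing, one such map $M$ arises from a set of pairs of deficiency at most $2\beta y$.

Let $Y$ be a complement of $\ker M$ in $X$, let $B_1$ be its inclusion, and let $B_2=M|_Y$. Let $\cE$ be the set of all $(aB_1,a'B_2)$ coming from these pairs. By Lemma~\ref{lem:basic}(1) and the minimality of $h$,
\[
\ell(\cE)\ge e(Y)+e(MY)-2\beta y\ge2h-4\beta y .
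\]
On the other hand,
\[
aB_1+a'B_2=a'za'^{-1}aB_1,
\]
so the sums form a set with $\ell\le e(Y)\le h$. This also gives $\ell(\cE)\le e(Y)+h$, whence $e(MY)\le h+2\beta y$. Lemma~\ref{lem:orbit} yields $h\ge(1-\gamma/2)(1-\beta)y\ge(1-\gamma)y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\gamma>0$. Choose $z\in\Gamma$ such that $Z=\im(z-1)$ has a sufficiently small dimension $r>0$. By Lemma~\ref{lem:all} and \eqref{eq:setwise}, $\orb(Z)\ge(1-2\gamma)r$. Let $P_j$ be the set of products of $j$ elements $aza^{-1}$ with $a\in A$. We claim that for $jr\le1-\gamma$,
\begin{equation}\label{eq:increment}
\ell(P_{j+1})\ge\ell(P_j)+r\bigl(1-(j+1)r-4\gamma\bigr).
\end{equation}

Let $w\in P_j$ and $W=\im(w-1)$. This is a balanced subspace of dimension at most $1-\gamma$. By Lemmas~\ref{lem:escape}(2) and~\ref{lem:basic}(3), the conjugates $z'=aza^{-1}$ for which $Z'=aZ$ satisfies $\dim(Z'\cap W)\le\gamma r$ form a set with $\ell\ge(1-2\gamma)r$.

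For such a conjugate put $u=z'w$. On $W^\perp$ we have $u-1=z'-1$, and $(z'-1)W^\perp$ has dimension $\dim(W+Z')-\dim W\ge(1-\gamma)r$. So, up to dimension $\gamma r$, the subspace $Z'$ lies in $\im(u-1)$, which is balanced and has dimension at most $(j+1)r$. The element $z'$ is determined by $Z'$ and a map $V/Z'^\perp\to Z'$. Hence the pairs $(z',w)$ that give a fixed $u$ form a set with $\ell\le(j+1)r^2+\gamma r+2r^2$. This proves \eqref{eq:increment}.

Each $P_j$ lies in a power of $A$. Summing \eqref{eq:increment} therefore gives $\ell(A)\ge1/2-O(\gamma)$, and $\gamma$ was arbitrary.
\end{proof}

\subsection{The product theorem}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Suppose that the theorem fails for some $\eta$, and take a sequence of counterexamples $(G,A)$ with $\eps\to0$. The choice $H=1$ shows that $|A|\ge|G|^\eta$.

Suppose first that the rank is bounded along a subsequence. If $A$ generates $G$, then Fact~\ref{f:bounded} gives the first alternative. Otherwise $H=\langle A\rangle$ gives the second, by Fact~\ref{f:gowers}. So the rank tends to infinity.

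We may therefore write $G=\widetilde G/Z$, where $\widetilde G$ is a classical quasisimple subgroup of some $I=I(V)$, and $|Z|$ and $[I:\widetilde G]$ are $|G|^{o(1)}$. For the orthogonal groups in characteristic $2$, we take $I$ to be the ambient symplectic group. Let $\widetilde A$ be the preimage of $A$, and put $B=\widetilde A\cup\widetilde A^{-1}\cup\{1\}$. Since $|A^3|\le|G|^{o(1)}|A|$, Ruzsa's triangle inequality shows that $B$ is an approximate group. It has $\ell(B)\le(1-\eta)/2$.

Let $\omega$ be a subspace of a component or an operator, with $\ell(B\omega)=0$. Let $H$ be the image in $G$ of its stabilizer in $\widetilde G$. Some coset of $H$ contains a $|G|^{-o(1)}$ fraction of $A$. As the second alternative fails, $[G:H]=|G|^{o(1)}$. Thus $\ell(I\omega)=0$, and $\|\omega\|=0$ by Lemma~\ref{lem:Iirr}. So $B$ is irreducible, which contradicts Theorem~\ref{thm:limit}.
\end{proof}

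\subsection{Covering the whole group}\label{sec:cover}

We now leave the limit notation, and all dimensions are ordinary ones.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We may assume that $\eta\le1$. Let $0<\delta\le\eta/2$, and let $\eps$ be given by Theorem~\ref{thm:product} for $\delta$. Let $B$ be a power of $A$ with $|B|\le|G|^{1-\delta}$, and suppose that the second alternative holds for $B$. Since $B$ contains a translate of $A$, it meets at least $[G:H]^\eta$ left cosets of $xHx^{-1}$. Therefore
\[
|B^2|\ge[G:H]^\eta|B\cap xH|\ge|G|^{\eps\eta/2}|B| .
\]
So $|B^3|\ge|G|^{\eps\eta/2}|B|$ in either alternative. Iterating, we find $k\le k(\eta,\delta)$ such that $B=A^k$ has size at least $|G|^{1-\delta}$.

If the rank is bounded in terms of $\eta$, then Fact~\ref{f:gowers} gives $B^3=G$ for small $\delta$. So assume that $G$ is classical of large rank and that $\delta$ is small in terms of $\eta$. We replace $G$ by its quasisimple cover acting on $V$, and $A,B$ by their preimages. Orthogonal groups are now taken with their quadratic forms. For a nondegenerate subspace $X$, let $G(X)$ be the subgroup of $G$ fixing $X^\perp$ pointwise. Note that $B^2$ has density at least $|F|^{-\delta n^2}$ in every subgroup of $G$.

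\medskip\noindent\emph{Step 1: $B^{O(1)}$ contains $G(U^\perp)$ for some nondegenerate $U$ of dimension $O(\delta n)$.}
For the linear groups this is Fact~\ref{f:ekl}. In the other cases, apply that fact to the subgroup $SL(W_0)$ acting on a dual pair of maximal totally singular subspaces $W_0,W_0'$. We obtain dual totally singular subspaces $W,W'$ of dimension $w=n/2-O(\delta n)$ with $SL(W)\subseteq B^8$.

Let $N$ be the unipotent radical of the stabilizer of $W$ in $G(W\oplus W')$. It is the additive group of symmetric, skew-Hermitian, or alternating forms on $W'$. By density, $B^2\cap N$ contains a form of rank at least $w/2$. This form has an orthogonal summand $\left(\begin{smallmatrix}0&1\\\pm1&0\end{smallmatrix}\right)$ with blocks of size $h\ge w/5$. A shear in $SL(W)$ adds an arbitrary matrix $y\pm y^*$ to its upper left block. So every form $y\pm y^*$ supported on $h$ coordinates is a difference of two of its conjugates, and every form $y\pm y^*$ lies in $B^{O(1)}$.

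Except for the symplectic groups in characteristic $2$, these forms make up all of $N$. The same argument applies to the opposite radical $N'$. The set $N\cdot SL(W)\cdot N'$ has density $|F|^{-O(1)}$ in $G(W\oplus W')$, so Fact~\ref{f:gowers} completes the step.

In the excluded case, the same argument gives the orthogonal group $\Omega(Q|_{U^\perp})$, where $U^\perp=W\oplus W'$ and $Q$ is a quadratic form on $V$ polarizing to the symplectic form. For $a\in G$, write $aQ=Q+\langle\cdot,v_a\rangle^2$. If $v_a=u+au'$ with $u,u'\in U$, then $a$ maps $Q+\langle\cdot,u'\rangle^2$ to $Q+\langle\cdot,u\rangle^2$. The stabilizer of such a form has index at least $|V|/4$. So under the spread measure, the event $v_a\in U+aU$ has probability at most $|U|^2(|V|/4)^{-\eta}<1$.

Choose $a\in A$ outside this event, and a nondegenerate $U'\ge U+aU$ of dimension $O(\delta n)$ with $v_a\notin U'$. The forms $Q$ and $aQ$ differ on $U'^\perp$, and $B^{O(1)}$ contains both of their groups $\Omega$ on that space. The intersection of these two groups fixes a nonzero vector of $U'^\perp$, so their product has density $|F|^{-O(1)}$ in $G(U'^\perp)$. Fact~\ref{f:gowers} again completes the step.

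\medskip\noindent\emph{Step 2: three conjugates of $H=G(U^\perp)$ reach any element.}
Let $Z$ be a subspace of dimension at most $3\dim U$. The stabilizer of a line has index at least $|F|^{cn}$. By a union bound over pairs of lines, the event $aU\cap Z\ne0$ has probability at most $|U||Z||F|^{-c\eta n}<1$. Hence, given $g\in G$, we can choose $a_1,a_2\in A$ such that the sum of $U+gU$, $U_1=a_1U$, and $U_2=a_2U$ is direct.

There is an isometric embedding $\psi\in\Hom(U,V)$ with $\psi U\cap(U_1+U_2)=0$ and
\[
\langle\psi x,y_1\rangle=\langle gx,y_1\rangle,\qquad\langle\psi x,y_2\rangle=\langle x,y_2\rangle\qquad(x\in U,\ y_i\in U_i).
\]
To construct it, take any linear map satisfying these equations, and a small nondegenerate subspace containing its image and $U_1+U_2$. Then correct the form by adding an injective map into the orthogonal complement of that subspace.

The maps $g|_U$ and $\psi$ have the same projection to $U_1$, and their projections to $U_1^\perp$ are injective and induce the same form. By Witt's theorem, some $h_1\in a_1Ha_1^{-1}$ satisfies $h_1g|_U=\psi$. Here there is ample room to adjust the determinant, the spinor norm, and the Dickson invariant. Likewise, some $h_2\in a_2Ha_2^{-1}$ takes $\psi$ to the inclusion of $U$. Then $h_2h_1g\in H$, so $g\in A^{O(k)}$. This completes the proof.
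\end{proof}

\end{document}
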